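\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\St}{\mathrm{St}}
\newcommand{\dry}{\mathrm{dry}}

\title{On Lakes of Wada for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\ge 3$, some geometrically finite Kleinian group in $\bS^3$ has as its limit set a Wada continuum with exactly $m$ lakes. There is also a finitely generated Kleinian group in $\bS^3$ with infinitely many invariant components.
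\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three or more disjoint domains in a sphere are called Lakes of Wada if they all have the same boundary; the name goes back to Yoneyama \cite{Yoneyama}. As in \cite{PW}, \emph{a continuum in $\bS^n$ is a \emph{Wada continuum} if its complement has at least three components and it is the boundary of each of them}.

Pankka and Wu \cite{PW} showed that, for $n\ge 3$, Lakes of Wada in $\bS^n$ can be both quasiconformal balls and John domains, which is impossible in the plane. They asked whether Lakes of Wada in space can also be produced by a dynamical system of bounded distortion, namely as Fatou components of a uniformly quasiregular map. The model for this question is a theorem of Mart\'i-Pete, Rempe, and Waterman \cite{MRW}, which answers a question of Fatou: infinitely many Fatou components of an entire function may share their boundary.

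In this article we consider the corresponding question for systems with no distortion at all, that is, for discrete groups of M\"obius transformations. In $\bS^2$ such a group has at most two invariant components \cite{Accola}, and hence its domain of discontinuity has $0$, $1$, $2$, or infinitely many components. We show that in $\bS^3$ every number occurs, even for geometrically finite groups.

\begin{theorem}[Wada limit sets]\label{thm:finite}
For every $m\ge 3$, there exists a torsion-free geometrically finite Kleinian group in $\bS^3$ whose domain of discontinuity has exactly $m$ components, all of which are invariant. Its limit set is a Wada continuum.
\end{theorem}

The counterpart of the theorem of Mart\'i-Pete, Rempe, and Waterman holds as well.

\begin{theorem}[Infinitely many lakes]\label{thm:infinite}
There exist a torsion-free geometrically finite Kleinian group $\Gamma$ in $\bS^3$, a non-trivial homomorphism $\chi\colon\Gamma\to\Z$, and distinct components $\Omega_i$, $i\in\Z$, of $\Gamma$ having the following properties:
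\begin{enumerate}
\item the boundary of each $\Omega_i$ is the entire limit set $\Lambda(\Gamma)$;
\item $\gamma\Omega_i=\Omega_{i+\chi(\gamma)}$ for all $\gamma\in\Gamma$ and $i\in \Z$; and
\item the kernel of $\chi$ is finitely generated.
\end{enumerate}
The remaining components of $\Gamma$ are round balls. In particular, $\ker\chi$ is a finitely generated Kleinian group with infinitely many invariant components.
\end{theorem}

We recall the terminology; see Kapovich \cite{Kapovich}. A \emph{Kleinian group in $\bS^n$} is a discrete group $\Gamma$ of M\"obius transformations of $\bS^n$, or equivalently of isometries of $\bH^{n+1}$. Its \emph{limit set} $\Lambda(\Gamma)$ is the accumulation set of an orbit in $\bH^{n+1}$, and $\Omega(\Gamma)=\bS^n\setminus\Lambda(\Gamma)$ is its \emph{domain of discontinuity}. The components of $\Omega(\Gamma)$ are the \emph{components of $\Gamma$}, and a component is \emph{invariant} if every element of $\Gamma$ maps it onto itself. The group is \emph{geometrically finite} if it is finitely generated and a metric neighborhood of the convex hull of $\Lambda(\Gamma)$ has finite volume modulo $\Gamma$.

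In terms of manifolds, Theorem \ref{thm:finite} gives a geometrically finite hyperbolic $4$-manifold whose conformal boundary has $m$ components, each of which carries the whole fundamental group.

\begin{remark}
By a theorem of Abikoff \cite{Abikoff}, if every limit point of a finitely generated Kleinian group in $\bS^2$ lies on the boundary of a component, then a subgroup of index at most two has an invariant component. This is the model for Makienko's conjecture on rational maps. By Theorem \ref{thm:infinite}, it fails in $\bS^3$, even if all subgroups of finite index are allowed.
\end{remark}

Infinitely generated groups in space with more than two invariant components go back to Tetenov; see the monograph of Apanasov \cite{Apanasov}. Finitely generated groups with two invariant components and a limit set which is not a sphere are also known; see e.g.\ \cite{DLMR}. We know of no published finitely generated example with more than two. Since Rickman's Picard theorem \cite{Rickman} bounds the number of values omitted by a quasiregular map in terms of dimension and distortion, one might expect the number of invariant components to be bounded in terms of the dimension. Such a bound does hold for finitely generated reflection groups (Proposition \ref{prop:reflection}), so our examples cannot come from finite-sided Coxeter polyhedra.

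Fibered $3$-manifolds were brought into the study of Kleinian groups in $\bS^3$ by Kapovich and Potyagailo \cite{KP}, who used them to disprove the Ahlfors finiteness theorem in this dimension; see also \cite{BM,Potyagailo}. They are our starting point too. We also use the reflection constructions of Vinberg and Davis \cite{VS,Davis}. The gluing of copies of one piece according to matching colorings is in the spirit of Leighton \cite{Leighton} and Agol \cite{Agol}.

\begin{remark}
The construction rests on a particular polyhedron in $\bH^4$, and our groups contain parabolic elements. We do not know whether there are convex cocompact examples, or examples in $\bS^n$ for all $n\ge4$. We make no claim that the lakes are balls, and we do not treat uniformly quasiregular maps.
\end{remark}

\subsubsection*{Outline of the proof}
Over each cell of the tiling of $\bH^3$ by regular ideal octahedra we erect a polyhedron in $\bH^4$ which has a roof, and a mirror at each vertex of the cell. Reflecting in the mirrors, we obtain a convex set made of a tree of copies of $\bH^3$. Its roofs join into infinite plates, each of which passes through infinitely many copies.

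We give some of the plates a color, leave the others dry, and reflect in the dry plates. The colors become invariant components, provided that distinct colors never touch, each color is connected, and each dry plate touches every color. To obtain a geometrically finite group, the coloring also has to be periodic.

These requirements conflict, since an octahedron has only eight neighbors and the number of colors is arbitrary. Two observations resolve this. First, a quotient of $\bH^3$ fibers over the circle, so a single copy has room for any number of disjoint connected sets reaching all mirrors, namely thickened fibers. Second, the colorings of two adjacent copies need to agree only along their common mirror. As we travel along a dry plate, the fibers may therefore be moved a little at each step, until every color has swept past the plate. A combinatorial lemma shows that all these motions fit into one periodic pattern.

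\subsubsection*{Organization of the article}
Section \ref{sec:tiling} collects properties of the tiling. In Section \ref{sec:polyhedra} we pass from periodic colorings to Kleinian groups, and in Section \ref{sec:moves} we reduce the construction of periodic colorings to a problem on a single copy. This problem is solved for infinitely many colors in Section \ref{sec:sweeping} and for $m$ colors in Section \ref{sec:regions}. The theorems are proved in Section \ref{sec:Wada}, which ends with the bound for reflection groups.

\section{The octahedral tiling}\label{sec:tiling}

\subsection{Cells and stars}
We use the projective model of $\bH^4$ in the unit ball of $\R^4$, and let $\bH^3=\{x_4=0\}$. The regular ideal octahedron
\[
v_0=\{x\in\bH^3\colon |x_1|+|x_2|+|x_3|\le 1\}
\]
is right-angled. Let $O$ be the group generated by the reflections in its eight faces; it acts also on $\bH^4$, preserving both sides of $\bH^3$. The images of $v_0$ are called \emph{cells}. They tile $\bH^3$, and $O$ acts simply transitively on the set $X$ of cells.

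Two cells are \emph{adjacent}, or \emph{neighbors}, if they share a face. Paths, connectedness, and the distance $d$ in $X$ refer to this graph. For $A\subset X$, we write $|A|$ for the union of the cells in $A$. Note that the cells meeting a connected open subset of $\bH^3$ form a connected set. Note also that adjacent cells are never equivalent under a torsion-free subgroup of $O$.

A \emph{wall} is a plane containing a face of a cell. A \emph{cusp} is a vertex of a cell, and the \emph{star} $\St(u)$ of a cusp $u$ is the set of cells having $u$ as a vertex. Placing $u$ at infinity in the upper half-space, we see that $\St(u)$ is a square grid, on which the stabilizer of $u$ in $O$ acts simply transitively. In particular, the six vertices of $v_0$ lie in different $O$-orbits. The opposite vertices $g(e_3)$ and $g(-e_3)$ of the cell $gv_0$, $g\in O$, are its \emph{poles}.

\begin{lemma}\label{lem:stars}
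Let $U$ be a set of cusps whose stars have mutual distance at least $3$, and let $S$ be the union of these stars. Then $X\setminus S$ is connected. If $u'\notin U$ is a vertex of $w\in S$, then $w$ has a neighbor in $\St(u')\setminus S$.
\end{lemma}

\begin{proof}
Place $u\in U$ at infinity. Then $|\St(u)|$ is the convex region above a graph over the plane. The triangles of this graph are connected through their edges, and around each of these edges the cells outside $\St(u)$ form a path. Hence the cells outside $\St(u)$ which meet $|\St(u)|$ form a connected set. They are within distance $2$ of $\St(u)$, and so lie outside $S$. Every passage of a path through $\St(u)$ can thus be replaced by a detour in $X\setminus S$.

For the second claim, let $w\in\St(u)$ with $u\in U$, and cross a face of $w$ which contains $u'$ but not $u$.
\end{proof}

\subsection{Subgroups of finite index}
For a wall $\Sigma$, we denote by $\St(\Sigma)$ the set of cells having a face in $\Sigma$.

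\begin{lemma}\label{lem:subgroup}
Let $s>0$. Every subgroup of finite index in $O$ contains a subgroup $G$, normal and of finite index in $O$, having the following properties:
\begin{enumerate}
\item if $y$ is a cusp or a wall, $g\in G$, and $gy\ne y$, then $d(\St(y),\St(gy))>s$; \label{it:far}
\item if both poles of a cell $w$ are $G$-equivalent to poles of a cell $v$, then $w\in Gv$. \label{it:poles}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $O$ is a right-angled Coxeter group, a subgroup $O'$ generated by some of the eight reflections is a retract of $O$; the retraction kills the other generators. As $O$ is residually finite, $O'$ is an intersection of subgroups of finite index.

For a normal subgroup it suffices to check \eqref{it:far} for the fourteen $y$ with $v_0\in\St(y)$. Then $\St(y)=O'v_0$, where $O'$ is a subgroup as above which fixes $y$. If $d(\St(y),g\St(y))\le s$, then $g\in O'aO'$ for an element $a$ of word length at most $s$. Choose, within the given subgroup, a normal subgroup $G'$ of finite index in $O$ such that $a\notin O'G'$ for each of the finitely many pairs $(O',a)$ with $a\notin O'$. Then $G'$ and all its subgroups satisfy \eqref{it:far}.

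Let $O_\pm$ be the stabilizer of $\pm e_3$. The retraction $\rho\colon O\to O_+$ kills $O_-$. Put $G=G'\cap\rho^{-1}(G')$. By normality, it suffices to check \eqref{it:poles} for $v=v_0$. If $w=gv_0$, the assumption means that $g\in Gp_+\cap Gp_-$ for some $p_\pm\in O_\pm$. Then $p_+p_-^{-1}\in G$, so $p_+=\rho(p_+)=\rho(p_+p_-^{-1})\in G'$. Hence $p_+\in G$ and $g\in G$.
\end{proof}

\subsection{Heights}
The complement of the Whitehead link is glued from one regular ideal octahedron \cite{Thurston-notes} and fibers over the circle \cite{Thurston-norm}. Its group and $O$ both have finite index in the symmetry group of the tiling. Taking their intersection, we obtain a torsion-free orientation-preserving subgroup $G_0$ of finite index in $O$ and a homomorphism $\phi\colon G_0\to\R$ with infinite cyclic image and finitely generated kernel. The stabilizer of a cusp in $G_0$ is a rank two group of translations of its star. Since the boundary tori fiber as well, $\phi$ is non-trivial on each of these stabilizers.

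Fix a \emph{height function} $h\colon X\to\R$ satisfying $h(gv)=h(v)+\phi(g)$ for $g\in G_0$. After scaling $h$ and $\phi$, we may assume that the heights of adjacent cells differ by at most $1$. We denote
\[
B(\theta,s)=\{v\in X\colon |h(v)-\theta|\le s\}.
\]

\begin{lemma}\label{lem:heights}
\begin{enumerate}
\item Every star meets every $B(\theta,1)$. Moreover, there exists $r_0\ge1$ such that $\St(u)\cap B(\theta,r_0)$ contains an infinite connected set for every cusp $u$ and every $\theta\in\R$. \label{it:meets}
\item Let $G\le G_0$ have finite index, and let $Y\subset X$ be connected and $G$-invariant. Then there exists $r$ such that, for all $\theta$ and $s$, any two cells of $Y\cap B(\theta,s)$ are joined by a path in $Y\cap B(\theta,s+r)$. \label{it:band}
\end{enumerate}
\end{lemma}

\begin{proof}
A star is connected, and $h$ is unbounded on it in both directions. So it contains a cell $v\in B(\theta,1)$. It is also preserved by a non-trivial translation $f\in\ker\phi$, which can be chosen of uniformly bounded length since there are finitely many $G_0$-orbits of cusps. Join $v$ to $fv$ by a shortest path in the star and take the $\langle f\rangle$-orbit of this path. This proves \eqref{it:meets}.

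For \eqref{it:band}, the group $F=G\cap\ker\phi$ is finitely generated. Let $t\in G$ generate $G/F$ and let $y\in Y$. Choose a finite connected set $E\subset Y$ which meets every $G$-orbit in $Y$ and contains $y$, $ty$, and the images of $y$ under a finite generating set of $F$. The sets $E_j=t^jFE$, $j\in\Z$, are connected and cover $Y$, and consecutive ones intersect. On $E_j$ we have $|h-j\phi(t)|\le \max_E|h|$. Thus $r=2\max_E|h|$ works.
\end{proof}

\section{Polyhedra and colorings}\label{sec:polyhedra}

\subsection{The chamber}
We use the following standard fact three times; cf.\ \cite{VS,Davis}. Facets are closed subsets of $\bH^4$, so facets sharing only an ideal point are disjoint.

\begin{lemma}\label{lem:reflect}
Let $P\subset\bH^4$ be a locally finite convex polyhedron with dihedral angles at most $\pi/2$. Let $\cM$ be a set of facets, any two of which are disjoint or orthogonal, and let $W$ be the group generated by the reflections in them. Then $W$ is the right-angled Coxeter group on $\cM$, and $WP$ is a convex polyhedron whose boundary is the union of the images of the facets not in $\cM$. For $x,x'\in P$, we have $wx=w'x'$ if and only if $x=x'$ and $w^{-1}w'$ is a product of reflections in facets of $\cM$ containing $x$.
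\end{lemma}

\begin{proof}
Glue copies of $P$, indexed by the abstract Coxeter group, according to the last rule. The result is a complete connected hyperbolic manifold. By the assumption on angles, its boundary is locally convex, so any two of its points are joined by a geodesic. Therefore its natural local isometry to $\bH^4$ is injective and has convex image.
\end{proof}

Let
\[
Q=\Big\{x\in\bH^4\colon |x_1|+|x_2|+|x_3|\le1,\ \ \max_{i\le3}|x_i|+\frac{x_4}{\sqrt2}\le1,\ \ 0\le x_4\le\frac1{\sqrt2}\Big\}.
\]
This polyhedron is one half of the ideal right-angled $24$-cell. It is the convex hull of eighteen ideal points: the vertices of $v_0$, and the points obtained from $(\pm\frac12,\pm\frac12,0,\frac1{\sqrt2})$ by permuting the first three coordinates. One facet is the \emph{floor} $v_0$. The others lie in hyperplanes $a\cdot x=1$, and they are
\begin{itemize}
\item eight \emph{sides}, with $a=(\pm1,\pm1,\pm1,0)$;
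\item six \emph{mirrors}, one at each vertex $\pm e_i$ of $v_0$, with $a=\pm e_i+e_4/\sqrt2$;
\item the \emph{roof}, with $a=\sqrt2\,e_4$.
\end{itemize}
The cosine of the dihedral angle between the facets given by $a$ and $b$ is
\[
\frac{1-a\cdot b}{\sqrt{(|a|^2-1)(|b|^2-1)}},
\]
and the hyperplanes are disjoint if this number is at least $1$. It follows that the roof meets the sides at angle $\pi/4$, that all other dihedral angles are $\pi/2$, and that the mirrors are mutually disjoint. The floor meets only the sides. The roof is an ideal cuboctahedron whose triangles lie in the sides and whose squares lie in the mirrors; in particular, no point of the roof lies on two sides.

The reflections in the facets of $Q$ generate a discrete group, which contains all groups below. The images of $Q$ under this group are called \emph{chambers}. For a cell $v=gv_0$, $g\in O$, we write $Q_v=gQ$ and denote the roof of $Q_v$ by $T_v$.

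\subsection{Plates}
A \emph{region} is the set $Z$ of cells in the closure of a complementary component of a family of mutually disjoint walls. The family may be empty, in which case $Z=X$. A \emph{boundary cell} of $Z$ is a cell of $Z$ with a face in $\partial|Z|$, and a \emph{cusp of $Z$} is a vertex of a cell of $Z$. Disjoint walls through a cusp $u$ of $Z$ cut the grid $\St(u)$ along parallel lines, so $\St(u)\cap Z$ is infinite.

For the rest of this section and in the next one, we fix a region $Z$ and a group $G\le O$ which preserves $Z$ and has finitely many orbits in it.

By Lemma \ref{lem:reflect}, $OQ$ is convex, and hence so is $C_0=\bigcup_{v\in Z}Q_v$. The facets of $C_0$ are the floor $|Z|$, one side over each wall bounding $|Z|$, one mirror for each cusp $u$ of $Z$, and the roofs $T_v$. Two distinct roofs meet if and only if their cells are adjacent, and then they are orthogonal. A roof meets a side of $C_0$ if and only if its cell is a boundary cell. The mirrors are mutually disjoint and orthogonal to all facets which they meet.

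Let $r_u$ be the reflection in the mirror at $u$. These reflections generate a free product $R$ of groups of order two. The polyhedron
\[
C_1=RC_0
\]
is convex, has dihedral angles at most $\pi/2$, and is invariant under $R\rtimes G$. Let $R_v\le R$ be generated by the reflections at the six vertices of $v$. The sets $gR_vT_v$, where $g\in R$ and $v\in Z$, are facets of $C_1$; we call them \emph{plates}. Two distinct plates meet if and only if they are of the form $gR_vT_v$ and $gR_wT_w$ for adjacent $v$ and $w$, and then they are orthogonal. The other facets of $C_1$ consist of floors and sides.

\subsection{Periodic colorings}
Let $\cA$ be either $\Z/m\Z$ or $\Z$; its elements are called \emph{colors}. A \emph{coloring of $Z$} is a map $c\colon Z\to\cA\cup\{\dry\}$ which never gives two distinct colors to adjacent cells. We use the convention $\dry+a=\dry$.

\begin{definition}\label{def:Wada-coloring}
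A \emph{Wada coloring} is a family $(c_g)_{g\in R}$ of colorings of $Z$ having the following properties.
\begin{enumerate}[label={\rm(W\arabic*)}]
\item We have $c_{gr_u}=c_g$ on $\St(u)\cap Z$. Thus $c_g(v)$ depends only on the plate $gR_vT_v$, and we call it the value of this plate. \label{W1}
\item For each $i\in\cA$, the union $L_i$ of the plates of color $i$ is non-empty and connected. \label{W2}
\item Every dry plate meets every $L_i$. \label{W3}
\item There are a subgroup $\Gamma_1$ of finite index in $R\rtimes G$ and a homomorphism $\chi\colon\Gamma_1\to\cA$ such that each $\gamma\in\Gamma_1$ maps plates of value $a$ to plates of value $a+\chi(\gamma)$. \label{W4}
\item Every $c_g$ gives the color $0$ to all boundary cells. \label{W5}
\end{enumerate}
\end{definition}

Given a Wada coloring, let $W$ be the group generated by the reflections in the dry plates. It is normalized by $\Gamma_1$, and $W\cap\Gamma_1$ is trivial because $\Gamma_1$ preserves $C_1$. We put
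\[
\Gamma=W\rtimes\Gamma_1
\]
and extend $\chi$ to $\Gamma$ by letting it vanish on $W$.

\begin{proposition}\label{prop:group}
The group $\Gamma$ is a geometrically finite Kleinian group, and $\ker\chi$ is finitely generated. There are distinct components $\Omega_i$, $i\in\cA$, of $\Gamma$ for which
\[
\gamma\Omega_i=\Omega_{i+\chi(\gamma)}\quad\text{and}\quad\partial\Omega_i=\Lambda(\Gamma).
\]
If $Z\ne X$, there are no other components. If $Z=X$, the other components are round balls.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reflect}, $C=WC_1$ is a $\Gamma$-invariant convex polyhedron. It is the union of finitely many $\Gamma$-orbits of chambers. Each vertex of one of these chambers is a vertex of infinitely many of them. Indeed, it suffices to consider $Q_v$ for $v\in Z$; for a vertex $u$ of the floor the set $\St(u)\cap Z$ is infinite, and a vertex of the roof is fixed by two generators of $R$. So these vertices have infinite stabilizers in $\Gamma$ and are limit points. Since $C$ is their convex hull, $\Lambda(\Gamma)=\overline C\cap\bS^3$ and $C$ is the convex hull of $\Lambda(\Gamma)$.

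The group $\Gamma$ acts freely, with finitely many orbits, on the connected and locally finite adjacency graph of the chambers in $C$. So it is finitely generated. Since a metric neighborhood of $Q$ has finite volume, $\Gamma$ is geometrically finite.

The nearest point retraction $\Omega(\Gamma)\to\partial C$ is equivariant, continuous, proper, and onto. Its fiber over a point consists of the endpoints of the outer normal rays at that point, and is connected. Thus the components of $\Gamma$ correspond equivariantly to those of $\partial C$.

Let $E$ be the union of the facets of $C_1$ other than the dry plates, so that $\partial C=WE$. The sets $L_i$ are mutually disjoint. If $Z=X$, the components of $E$ are the sets $E_i=L_i$ and the hyperplanes $g\bH^3$, $g\in R$. If $Z\neq X$, then every floor meets a side, and by \ref{W5} every side meets $L_0$ and no other $L_i$. In this case the components of $E$ are the sets $E_i=L_i$ for $i\ne0$, and the union $E_0$ of $L_0$ with all floors and sides.

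By \ref{W3}, every generator of $W$ fixes a point of $E_i$, so $WE_i$ is connected. By Lemma \ref{lem:reflect}, distinct components of $E$ have disjoint $W$-orbits. Hence the sets $WE_i$ are distinct components of $\partial C$, and they give the components $\Omega_i$. Further components occur only if $Z=X$. They are hyperplanes and give round balls. The formula for $\gamma\Omega_i$ follows from \ref{W4}.

The roofs in $WL_0$ have a connected and locally finite intersection graph, on which $\ker\chi$ acts with finite stabilizers. Two such roofs which are $\Gamma$-equivalent are equivalent under $\ker\chi$, so there are finitely many orbits. Hence $\ker\chi$ is finitely generated.

Finally, $\ker\chi$ is an infinite normal subgroup of the non-elementary group $\Gamma$. It therefore has limit set $\Lambda(\Gamma)$ and acts minimally on it. Since $\partial\Omega_i$ is a non-empty closed subset of $\Lambda(\Gamma)$ invariant under $\ker\chi$, we have $\partial\Omega_i=\Lambda(\Gamma)$.
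\end{proof}

\section{States and moves}\label{sec:moves}

\subsection{Systems of states}
Fix a homomorphism $\chi_0\colon G\to\cA$, which is trivial if $\cA$ is finite.

\begin{definition}
A \emph{state} is a coloring $c$ of $Z$ together with, for each color $i$, a connected set $K_i\subset c^{-1}(i)$, called the \emph{trunk}, which meets the star of every cusp of $Z$. We require that $c(gv)=c(v)+\chi_0(g)$ and $gK_i=K_{i+\chi_0(g)}$ for $g\in G$.

Let $U$ be a $G$-orbit of cusps of $Z$. Two states $(c,(K_i))$ and $(c',(K'_i))$ differ by a \emph{$U$-move} if, for every $u\in U$ and every color $i$,
\[
c=c'\ \text{ on }\ \St(u)\cap Z\qquad\text{and}\qquad K_i\cap K_i'\cap\St(u)\ne\emptyset.
\]
For a cell $v$, a \emph{$v$-move} is a $U$-move where $U$ is the orbit of a pole of $v$.
\end{definition}

Let the group $\cT$ of \emph{shifts} be $\Z$ if $\cA=\Z$, and trivial otherwise. It acts on states by adding a constant to all colors. The action is free and respects moves. Since a move preserves the color of some cell, it never takes a state to a non-trivial shift of itself.

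\begin{definition}
A \emph{system} is a non-empty set $\cS$ of states, consisting of finitely many $\cT$-orbits, such that the following hold for every state in $\cS$, every $v\in Z$, and every color $i$.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item If $v$ has color $i$, then a sequence of $v$-moves within $\cS$ leads to a state in which $v$ belongs to the trunk of color $i$. \label{S1}
\item If $v$ is dry, then a sequence of $v$-moves within $\cS$ leads to a state in which a neighbor of $v$ has color $i$. \label{S2}
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:system}
Suppose that there is a system whose states give the color $0$ to all boundary cells. Then there is a Wada coloring for which $G\le\Gamma_1$ and $\chi|_G=\chi_0$. If $\cA$ is finite, then $\chi$ is trivial.
\end{proposition}

\subsection{Periodic realization}
Let $I$ be the finite set of $G$-orbits of cusps of $Z$, and let $\bar R$ be the free product of groups of order two with generators $s_U$, $U\in I$. The next lemma distributes states over $\bar R$ periodically, in such a way that each line of the Cayley tree with two alternating labels carries every state it could possibly carry.

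\begin{lemma}[Periodic realization]\label{lem:periodic}
Let $\cS$ be a non-empty set of states consisting of finitely many $\cT$-orbits. There is a map $\bar R\to\cS$, $g\mapsto\sigma_g$, having the following properties:
\begin{enumerate}
\item $\sigma_g$ and $\sigma_{gs_U}$ differ by a $U$-move; \label{it:a}
\item if $U\neq U'$, then every state which can be reached from $\sigma_g$ by $U$-moves and $U'$-moves within $\cS$ equals $\sigma_{gk}$ for some $k\in\langle s_U,s_{U'}\rangle$; \label{it:b}
\item there are a subgroup $\bar R_1\le\bar R$ of finite index and a homomorphism $\psi\colon\bar R_1\to\cT$ for which $\sigma_{kg}=\sigma_g+\psi(k)$ for all $k\in\bar R_1$ and $g\in\bar R$. \label{it:c}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widehat\cS=\cS\times\{+,-\}$. A \emph{$U$-switch} is a $\cT$-equivariant map $\pi\colon\widehat\cS\to\widehat\cS$ with $\pi^2=\mathrm{id}$ such that the states underlying $x$ and $\pi x$ differ by a $U$-move for every $x$. The identity is a $U$-switch. If the states underlying $x\ne y$ differ by a $U$-move, then $x$ and $y$ lie in different $\cT$-orbits. Hence there is a $U$-switch which exchanges $x$ and $y$ and fixes all other orbits pointwise.

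\smallskip
\emph{Step 1: one pair.} Fix a pair $p=\{U,U'\}$, and let $\Pi$ be the group generated by all $U$-switches and $U'$-switches. The orbit $\Pi x$ consists of all elements whose states can be reached from that of $x$ by moves of these two kinds. Let $j(x)\ge0$ generate the stabilizer of $\Pi x$ in $\cT$.

There exists $\eta\in\Pi$ which shifts every $x$ by $\pm j(x)$. Indeed, let $\sigma\in\cS$ and $j=j(\sigma,+)$. Let $\kappa$ be the switch exchanging $(\sigma,+)$ and $(\sigma,-)$. Following a sequence of moves from $\sigma$ to $\sigma+j$, we find $\mu\in\Pi$ which is the identity on $\cS\times\{-\}$ and maps $(\sigma,+)$ to $(\sigma+j,+)$. Then $\mu\kappa\mu^{-1}\kappa$ shifts the $\cT$-orbit of $(\sigma,\pm)$ by $\pm j$ and fixes everything else. We let $\eta$ be the product of these elements over representatives $\sigma$ of $\cS/\cT$.

Each $\Pi x$ consists of finitely many orbits of $2j(x)\Z$. Since $\widehat\cS/\cT$ is finite, there is a finite set $\Pi'\subset\Pi$ such that, for every $x$, the set $\Pi'x$ meets all of these orbits. By equivariance,
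\begin{equation}\label{eq:explore}
\bigcup_{k\in\Z}\Pi'\eta^{2k}x=\Pi x\qquad\text{for all }x\in\widehat\cS.
\end{equation}

Consider the complete bipartite graph whose two vertex classes are disjoint copies of the sets of $U$-switches and of $U'$-switches. A \emph{loop} is a closed walk in this graph based at the identity $U$-switch, and its \emph{product} is the composition of the switches it visits, applied in order. Every element of $\Pi$ is the product of a loop, and reversing a loop inverts its product. Let $\alpha_p$ be a loop of positive length which first, for each element of $\Pi'$, runs through a loop with that product and back again, and then runs through a loop with product $\eta$.

\smallskip
\emph{Step 2: balancing.} For $U\in I$, let $\cL_U$ be the finite set of $U$-switches occurring in the loops $\alpha_p$ with $U\in p$. Fix $p=\{U,U'\}$ and an even number $N$ exceeding the length of $\alpha_p$. Give each edge between $\cL_U$ and $\cL_{U'}$ the multiplicity $N$ minus the number of times it is traversed by $\alpha_p$. This multigraph is connected and has even degrees, so it has an Euler loop $\beta_p$. The loop
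\[
\omega_p=\alpha_p\,\alpha_p\,\beta_p\,\beta_p^{-1}
\]
has product $\eta^2$, and traverses every edge between $\cL_U$ and $\cL_{U'}$ exactly $N_p=2N$ times.

Form a cycle graph whose edges are labelled by the successive switches of $\omega_p$. Each of its vertices lies on one $U$-edge and one $U'$-edge, and each pair of labels occurs at exactly $N_p$ vertices. So we may identify the vertex set with $\cL_U\times\cL_{U'}\times\{1,\dots,N_p\}$, the first two coordinates being the labels at the vertex. Crossing the $U$-edge is an involution of this set which preserves the $\cL_U$-coordinate, and similarly for $U'$.

\smallskip
\emph{Step 3: all pairs at once.} Let
\[
\Theta=\prod_{U\in I}\cL_U\times\prod_p\{1,\dots,N_p\}.
\]
A point $t=((\pi_U),(n_p))$ of $\Theta$ determines a vertex $(\pi_U,\pi_{U'},n_p)$ on the cycle of each pair $p=\{U,U'\}$. Define $t\cdot s_U$ by crossing the $U$-edge on the cycles of all pairs containing $U$, leaving $n_p$ unchanged when $U\notin p$. This is a well-defined involution, because $\pi_U$ does not change and each $U'\neq U$ occurs in only one pair with $U$. The formula
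\[
(t,x)\cdot s_U=(t\cdot s_U,\ \pi_U x)
\]
thus defines a right action of $\bar R$ on $\Theta\times\widehat\cS$ commuting with $\cT$. Fix a point $z$ of this set, and let $\sigma_g$ be the state underlying $z\cdot g$.

Property \eqref{it:a} is immediate. For \eqref{it:c}, let $\bar R_1$ be the stabilizer of the $\cT$-orbit of $z$, and define $\psi$ by $z\cdot k=z+\psi(k)$. For \eqref{it:b}, let $k$ run along the Cayley line of $\langle s_U,s_{U'}\rangle$. Then the vertex determined by $z\cdot gk$ runs around the cycle of $\{U,U'\}$ infinitely often in both directions, while the $\widehat\cS$-coordinate is transformed by the labels. If $x$ is this coordinate at the beginning of one round, then all elements on the left-hand side of \eqref{eq:explore} occur along the line. This proves \eqref{it:b}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
Let $g\mapsto\bar g$ be the homomorphism $R\to\bar R$ given by $r_u\mapsto s_{Gu}$. Let $c_g$ and $K_i(g)$ be the coloring and the trunks of $\sigma_{\bar g}$. Then \ref{W1} and \ref{W5} hold.

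The union of the roofs $gT_v$, $v\in K_i(g)$, is connected, and by the definition of a move it meets the corresponding union for each $gr_u$. So the union of these sets over $g\in R$ is a connected subset of $L_i$. Given a plate $gR_vT_v$, let $u$ and $u'$ be the poles of $v$; they lie in different $G$-orbits. By \eqref{it:b} of Lemma \ref{lem:periodic}, every state reachable from $\sigma_{\bar g}$ by $v$-moves occurs at some element of $g\langle r_u,r_{u'}\rangle\subset gR_v$. Hence \ref{S1} gives \ref{W2}, and \ref{S2} gives \ref{W3}.

Let $\Gamma_1$ consist of the elements $kf$ with $k\in R$, $\bar k\in\bar R_1$, and $f\in G$, and put $\chi(kf)=\psi(\bar k)+\chi_0(f)$. Conjugation by $f$ does not change the image in $\bar R$, so $\Gamma_1$ is a subgroup of finite index and $\chi$ is a homomorphism. The element $kf$ maps the roof $gT_v$ to $k(fgf^{-1})T_{fv}$, whose value is $c_{kg}(fv)=c_g(v)+\chi(kf)$. This is \ref{W4}.
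\end{proof}

\section{Sweeping}\label{sec:sweeping}

\begin{proposition}\label{prop:infinite}
For $Z=X$ and $\cA=\Z$, there exist a subgroup $G\le O$ of finite index and an epimorphism $\chi_0\colon G\to\Z$ which admit a system.
\end{proposition}

\subsection{The states}
By Lemma \ref{lem:subgroup}, we may choose $G_1\le G_0$ of finite index so that the stars of distinct $G_1$-equivalent cusps have distance at least $3$. There are finitely many sets of the form $X\setminus G_1\St(u)$. By Lemma \ref{lem:stars}, each of them is connected and within distance $1$ of every cell. Lemma \ref{lem:heights} therefore gives $r\ge2$ with the following property.
\begin{equation}\label{eq:avoid}
\parbox{0.84\textwidth}{For every cusp $u$ and every $\theta$, any two cells of $B(\theta,2r)$ are joined by a path in $B(\theta,3r)$ which avoids $G_1\St(u)$, except possibly at its endpoints.}
\end{equation}

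Next choose $G\le G_1$ of finite index which satisfies \eqref{it:poles} of Lemma \ref{lem:subgroup} and for which $\phi(G)=\tau\Z$ with $\tau>6r+3$. Let $\chi_0=\phi/\tau$ and $F=\ker\chi_0$.

We call an $F$-invariant set $A\subset X$ a \emph{layer at level $\theta\in\R$} if
\begin{enumerate}[label=(\roman*)]
\item $A\subset B(\theta,3r+1)$, \label{L1}
\item $A\cap B(\theta,2r)$ meets every star, and \label{L2}
\item $A\cap B(\theta,2r)$ is contained in one component $K$ of $A$. \label{L3}
\end{enumerate}
The set $K$ is then $F$-invariant. A layer at a given level defines a state: for $g\in G$ the cells of $gA$ have color $\chi_0(g)$ with trunk $gK$, and all other cells are dry. By the choice of $\tau$, cells of distinct colors are not adjacent.

Let $\cS$ be the set of these states. It is invariant under shifts. After a shift the level lies in $[0,\tau]$, and a bounded range of heights contains finitely many $F$-orbits of cells. So $\cS/\cT$ is finite.

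\subsection{The moves}

\begin{proof}[Proof of Proposition \ref{prop:infinite}]
We verify \ref{S1} and \ref{S2} for a cell $v$. By shift invariance, it suffices to treat the color $i=0$. Let the given state come from a layer $A$ at level $\theta_0$.

Let $U_0$ and $U_1$ be the $G$-orbits of the poles of $v$, and let $S_0$ and $S_1$ be the unions of the corresponding stars; the indices of $U_j$ and $S_j$ are read modulo $2$. By the choice of $G$,
\[
S_0\cap S_1=Gv.
\]
Choose a monotone sequence $\theta_0,\theta_1,\dots,\theta_\ell=h(v)$ with steps of size at most $1$. Put $A_{-1}=A$, $\theta_{-1}=\theta_0$, and
\[
A_j=(A_{j-1}\cap S_j)\cup\big(B(\theta_j,3r)\setminus S_j\big),\qquad j=0,\dots,\ell.
\]
We claim that $A_j$ is a layer at level $\theta_j$, whose state differs from that of $A_{j-1}$ by a $U_j$-move.

All $A_j$ have the same intersection with $Gv$. This intersection is empty if $v$ is dry, and equals $Fv$ if $v$ has color $0$. Since the levels move towards $h(v)$, it stays in $B(\theta_j,3r+1)$. For $j\ge1$, the set $S_j\setminus Gv$ is disjoint from $S_{j-1}$, and so
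\begin{equation}\label{eq:trace}
A_j\cap(S_j\setminus Gv)=A_{j-1}\cap(S_j\setminus Gv)=B(\theta_{j-1},3r)\cap(S_j\setminus Gv).
\end{equation}
This gives \ref{L1} for $j\ge1$; for $j=0$ it is clear. Property \ref{L3} follows from \eqref{eq:avoid}.

If $u\notin U_j$, then by Lemmas \ref{lem:heights} and \ref{lem:stars} the star of $u$ contains a cell of $B(\theta_j,2)\setminus S_j$, and this cell belongs to $A_j$. If $u\in U_j$, then $\St(u)$ contains a cell of
\begin{equation}\label{eq:common}
A_{j-1}\cap B(\theta_{j-1},2r)\cap A_j\cap B(\theta_j,2r).
\end{equation}
For $j=0$ this is \ref{L2} for $A$. For $j\ge1$, two adjacent cells cannot both lie in $Gv$, so $\St(u)$ contains a cell of $B(\theta_j,2)\setminus Gv$, and \eqref{eq:trace} applies to it. This proves \ref{L2}. The cells in \eqref{eq:common} belong to both trunks of color $0$, and by equivariance the other colors behave in the same way. Since $A_j$ and $A_{j-1}$ agree on $S_j$, the claim follows.

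The last level is $h(v)$. If $v$ has color $0$, it therefore belongs to the trunk of $A_\ell$, which gives \ref{S1}. If $v$ is dry, it has a neighbor outside $S_\ell$ by Lemma \ref{lem:stars}. This neighbor belongs to $A_\ell$, which gives \ref{S2}.
\end{proof}

\section{Regions with boundary}\label{sec:regions}

When $Z=X$, the floors produce round components. To join these to one of the lakes we need a region with boundary. The walls bounding it disconnect the thickened fibers, and we reconnect the pieces inside collars of these walls.

\begin{proposition}\label{prop:finite}
For $\cA=\Z/m\Z$, there exist a region $Z\ne X$ and a group $G\le O$, preserving $Z$ with finitely many orbits, which admit a system whose states give the color $0$ to all boundary cells.
\end{proposition}

\subsection{Collars}
Fix a wall $\Sigma$. Let $X^+$ be the set of cells on one side of it, and let $D\subset\partial\bH^3$ be the open disk on that side. The stabilizer $H$ of $X^+$ in $O$ is generated by three reflections. It acts on $\Sigma$ and on $D$ as an ideal triangle group, and it is transitive on the boundary cells of $X^+$.

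For $A\subset X^+$, let $V(A)$ be the set of those vertices of cells of $A$ which lie in $D$. We call $A$ \emph{thin} if it is $H$-invariant and $V(A)$ is the $H$-orbit of a compact subset of $D$. Then $V(A)$ is countable and closed in $D$.

Finite unions of thin sets are thin, and so is the $H$-orbit of a cell. If $p\in D$ is a cusp, then the vertices of the cells within a given distance of $\St(p)$ accumulate only at $p$, as is seen by placing $p$ at infinity. Hence, for $E\subset X^+$ finite and $s\ge0$, the $s$-neighborhood in $X^+$ of $H(E\cup\St(p))$ is thin.

\begin{lemma}\label{lem:thin}
Let $A$ be thin. The cells having a vertex in $D\setminus V(A)$ all lie in one component of $X^+\setminus A$. This component is $H$-invariant and meets the star of every cusp in $\partial D$.
\end{lemma}

\begin{proof}
The open set $D\setminus V(A)$ is connected. Cover it by round disks contained in it. The open half-spaces over these disks have connected union. They miss $|A|$, since a cell is the convex hull of its vertices. So the cells meeting this union form a connected subset of $X^+\setminus A$, which contains all cells with a vertex in $D\setminus V(A)$. The invariance follows.

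Place a cusp $u\in\partial D$ at infinity, so that $D$ is a half-plane. Since $u$ is a parabolic fixed point of $H$, the set $V(A)$ stays within bounded Euclidean distance of the line $\partial D$. The vertices of the grid $\St(u)$ in $D$ do not.
\end{proof}

\begin{lemma}\label{lem:collar}
There exist $H$-invariant connected sets $J'_i\subset J_i\subset X^+$ for $0\le i\le m$, a set $Y\subset X^+$ consisting of finitely many $H$-orbits, and a number $\lambda$ having the following properties.
\begin{enumerate}
\item The sets $J_i$ have mutual distance at least $5$. Each $J_i'$ meets the star of every cusp in $\partial D$, and $J'_0$ contains the boundary cells of $X^+$. \label{C1}
\item For $i<m$, there is a path $\ell_i\subset X^+$ from $J'_m$ to $J'_i$ having distance at least $5$ from each $J_j$ with $j\ne i,m$. \label{C2}
\item The set $Y$ contains the $5$-neighborhoods in $X^+$ of all $J'_i$ and $\ell_i$. It meets the star of each cusp in $D$ in a finite set. \label{C3}
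\item For each $i$, every cell of $X^+\setminus Y$ adjacent to $Y$ is joined to $J'_i$ by a path of length at most $\lambda$ in $J_i\cup(X^+\setminus Y)$. \label{C4}
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $J_i$ inductively. Let $A$ be the $4$-neighborhood in $X^+$ of $J_0\cup\dots\cup J_{i-1}$. Choose a cusp $p_i\in D\setminus V(A)$ and a cell $w_i\in\St(p_i)$. In the component given by Lemma \ref{lem:thin}, choose a finite connected set $E_i$ which contains $w_i$ and its images under the generators of $H$, and which meets a star from each of the three $H$-orbits of cusps in $\partial D$. For $i=0$, where $A$ is empty, we also include a boundary cell. Then $J'_i=HE_i$ and $J_i=H(E_i\cup\St(p_i))$ satisfy \eqref{C1}.

For \eqref{C2}, let $A$ be the $4$-neighborhood in $X^+$ of the union of the $J_j$ with $j\ne i,m$. The stars of $p_i$ and $p_m$ miss $A$, so $p_i,p_m\notin V(A)$. Lemma \ref{lem:thin} gives a path from $w_m$ to $w_i$ outside $A$.

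If a union of cells is convex, then so is the union of all cells meeting it; this is the convexity of cubical neighborhoods \cite[Lemma 13.15]{HW} in the CAT(0) square complex dual to the tiling. Apply this operation to $X\setminus X^+$ sufficiently many times, and let $Y$ be the part of the result in $X^+$. This gives the first part of \eqref{C3}. The second part holds because $V(Y)$ is closed and discrete in $D$, whereas the other vertices of the cells in the star of a cusp converge to that cusp.

By convexity, every cell of $X^+\setminus Y$ has a vertex in $D\setminus V(Y)$. So $X^+\setminus Y$ is connected by Lemma \ref{lem:thin}. It meets $\St(p_i)$, and hence $J_i\cup(X^+\setminus Y)$ is connected. Since the cells adjacent to $Y$ in $X^+$ form finitely many $H$-orbits, \eqref{C4} follows.
\end{proof}

We call $Y$ the \emph{collar}. Using $O$, we transport these sets to both sides of every wall in $O\Sigma$.

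\subsection{Trunks}

\begin{lemma}\label{lem:trunks}
There exist a region $Z\ne X$, a torsion-free group $G\le O$ preserving $Z$ with finitely many orbits, and $G$-invariant connected sets $K_0,\dots,K_m\subset Z$ having the following properties.
\begin{enumerate}
\item The sets $K_i$ have mutual distance at least $5$. \label{T1}
\item Each $K_i$ meets the star of every cusp of $Z$, and $K_0$ contains all boundary cells. \label{T2}
\item For $i<m$, there is a path in $Z$ from $K_m$ to $K_i$ having distance at least $5$ from each $K_j$ with $j\neq i,m$. \label{T3}
\item If both poles of $w\in Z$ are $G$-equivalent to poles of $v\in Z$, then $w\in Gv$. \label{T4}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0$ and $r$ be given by Lemma \ref{lem:heights}, applied to the whole of $X$. Denote by $\widehat B(\theta)$ the component of $B(\theta,r_0+r)$ containing $B(\theta,r_0)$.

Choose $\widetilde G\le G_0$ as in Lemma \ref{lem:subgroup} so that the walls in $\widetilde G\Sigma$ are mutually disjoint, collars of distinct walls in $\widetilde G\Sigma$ have distance more than $2\lambda+10$, and $\phi(\widetilde G)=\tau\Z$ with
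\[
\tau/(m+1)\ge2(r_0+r+\lambda)+5.
\]
Let $Z$ be a region cut out by $\widetilde G\Sigma$, and let $G$ be its stabilizer in $\widetilde G$. Cells of $Z$ which are $\widetilde G$-equivalent are $G$-equivalent. So $G$ has finitely many orbits in $Z$, and \eqref{T4} holds.

Let $Z^\circ$ be the complement in $Z$ of the collars of the walls bounding $|Z|$, and let
\[
B_i=Z^\circ\cap\bigcup_{k\in\Z}\widehat B\Big(\frac{i\tau}{m+1}+k\tau\Big),\qquad 0\le i\le m.
\]
We define $K_i$ as the union of $B_i$, the copies of $J'_i$ in the collars in $Z$, and all paths to these copies, as in \eqref{C4} of Lemma \ref{lem:collar}, which start in $B_i$. This is a $G$-invariant subset of $Z$.

Let $i\neq j$. The set $B_i$ together with its paths has distance at least $5$ from $B_j$ together with its paths, by comparison of heights. In each collar, $K_i$ is contained in the copy of $J_i$. Thus \eqref{C1} and \eqref{C3} of Lemma \ref{lem:collar} show that $K_i$ has distance at least $5$ from the copies of $J'_j$. This proves \eqref{T1}. For the same reason, a copy of $\ell_i$ satisfies \eqref{T3}.

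We show next that $K_i$ is connected. The set $X\setminus Z^\circ$ is the union of mutually non-adjacent pieces, each consisting of a collar and the half-space behind it. Each $\widehat B(\theta)$ meets every star, and hence every piece. Consider a path between two pieces within one of the sets $\widehat B(\theta)$ defining $B_i$. Each of its maximal subpaths in $Z^\circ$ begins and ends next to a collar, and so connects, within $K_i$, the copies of $J'_i$ in these collars. Therefore all copies of $J'_i$ lie in one component of $K_i$. Every cell of $B_i$ is joined to one of them in the same way.

It remains to prove \eqref{T2}. The claims on boundary cells, and on cusps of walls bounding $|Z|$, follow from \eqref{C1} of Lemma \ref{lem:collar}. For any other cusp $u$ of $Z$ we have $\St(u)\subset Z$, and $\St(u)\cap\widehat B(\theta)$ contains an infinite connected set. The collars are mutually non-adjacent and meet $\St(u)$ in finite sets, so this set meets $Z^\circ$.
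\end{proof}

\subsection{The states}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Take $Z$, $G$, and $K_0,\dots,K_m$ from Lemma \ref{lem:trunks}, and identify the colors with $0,\dots,m-1$. Let $K_i^+$ be the $1$-neighborhood of $K_i$ in $Z$, and let $N$ be the component of $Z\setminus\bigcup_{i<m}K_i^+$ containing $K_m$. It is $G$-invariant and, by \eqref{T3} of Lemma \ref{lem:trunks}, adjacent to $K_i^+$ for every $i<m$.

Each component of $Z\setminus N$ is adjacent to $N$, and so contains some $K_i^+$ with $i<m$. We claim that it contains only one. Otherwise there is a closed path which runs from $K_i^+$ to another $K_j^+$ outside $N$ and returns through $N$, using exactly one edge between $N$ and $K_i^+$. Since $|Z|$ is simply connected, this path is, modulo $2$, a sum of $4$-cycles around edges of the tiling. A $4$-cycle which meets $K_i^+$ misses the other $K^+_j$, so it has an even number of edges between $N$ and $K_i^+$. This is a contradiction. Hence $Z\setminus N$ has exactly $m$ components $Z_i\supset K_i^+$.

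Call a cell of $Z\setminus N$ \emph{permanent} if it is not adjacent to $N$. All cells of $K_0,\dots,K_{m-1}$ are permanent. Let $\cS$ be the finite set of all states in which, for each color $i$, the permanent cells of $Z_i$ have color $i$, the other cells of $Z_i$ have color $i$ or are dry, and the trunk of color $i$ contains $K_i$. The boundary cells then have color $0$. Two states in $\cS$ differ by a $U$-move as soon as their colorings agree on the stars of the cusps in $U$.

Let $v\in Z$, and let $S_0$ and $S_1$ be the sets of cells of $Z$ having a vertex $G$-equivalent to the first and to the second pole of $v$, respectively. Then $S_0\cap S_1=Gv$. Starting from any state, first dry all non-permanent cells outside $S_0$, and then all those outside $Gv$, using the sets $K_i$ as trunks. These are two $v$-moves, and the result depends only on the value at $v$. So any two states in $\cS$ with the same value at $v$ are joined by $v$-moves.

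If $v$ has color $i$, then $v\in N\cup Z_i$. Give this connected set the color $i$, take it as the trunk, and let all remaining non-permanent cells be dry. This state shows \ref{S1}. If $v$ is dry, then it is not permanent, so it has a neighbor $w\in N$, and $w\notin Gv$. Give $Gw$ the color $i$ and let all other non-permanent cells be dry. This state shows \ref{S2}.
\end{proof}

\section{Lakes of Wada}\label{sec:Wada}

\subsection{Proofs of the main theorems}
By Selberg's lemma, a finitely generated Kleinian group has a torsion-free orientation-preserving subgroup of finite index. Passing to it does not change the limit set, and it preserves geometric finiteness and the finite generation of $\ker\chi$.

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Propositions \ref{prop:infinite} and \ref{prop:system} give a Wada coloring with $Z=X$, $\cA=\Z$, and $\chi$ non-trivial. The claims follow from Proposition \ref{prop:group}.
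\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Propositions \ref{prop:finite} and \ref{prop:system} give a Wada coloring with $Z\ne X$, $\cA=\Z/m\Z$, and $\chi$ trivial. By Proposition \ref{prop:group}, the group $\Gamma$ has exactly $m$ components, and each of them is invariant and has boundary $\Lambda(\Gamma)$.

It remains to see that $\Lambda(\Gamma)$ is connected. It separates a point of $\Omega_0$ from a point of $\Omega_1$. By the Phragm\'en--Brouwer property of $\bS^3$, so does one of its components. No proper closed subset of $\Lambda(\Gamma)$ does, since every ball centered on $\Lambda(\Gamma)$ meets both $\Omega_0$ and $\Omega_1$. Thus $\Lambda(\Gamma)$ is a Wada continuum.
\end{proof}

\subsection{Lakes of Wada for reflection groups}
We end with the bound mentioned in the introduction. It does not apply to the groups $W$ above, which are generated by infinitely many reflections.

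\begin{proposition}\label{prop:reflection}
For each $n\ge2$ there exists $q(n)$ such that a Kleinian group in $\bS^n$ generated by finitely many reflections has at most $q(n)$ invariant components.
\end{proposition}

\begin{proof}
Let $\Gamma$ be such a group, non-trivial. It has a finite-sided Coxeter polyhedron, and we may assume that the origin is an interior point of it. The facets cut off open caps $D_1,\dots,D_k\subset\bS^n$ of radii $\rho_1\le\dots\le\rho_k<\pi/2$. Let $s_j$ be the reflection in $\partial D_j$.

Since the polyhedron has no obtuse angles, the distance $\delta$ between the centers of $D_i$ and $D_j$, $i\neq j$, satisfies $\cos\delta\le\cos\rho_i\cos\rho_j$. So no cap contains the center of another. As in the proof of Besicovitch's covering theorem, the number of caps whose closures meet the closure of the smallest cap $D_1$ is bounded in terms of $n$. Hence the set
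\[
\Phi=\partial D_1\setminus\bigcup_{j>1}\overline{D_j}\subset\Omega(\Gamma)
\]
has at most $q(n)$ components.

It suffices to show that every invariant component $\Omega$ meets $\Phi$. The spheres fixed by reflections in $\Gamma$ are locally finite in $\Omega$. By invariance, $\Omega$ contains a point $x$ outside all $\overline{D_j}$. Join $x$ to $s_1x$ by a path in $\Omega$ which crosses these spheres one at a time. The crossings spell a word in $s_1,\dots,s_k$ representing $s_1$. In a Coxeter group every such word contains the letter $s_1$, and at the corresponding crossing the path lies in a $\Gamma$-image of $\Phi$. Since $\Omega$ is invariant, it meets $\Phi$.
\end{proof}

\end{document}
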